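\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Multiphase Flow with Arbitrary Corey Exponent]
{Global Entropy Solutions and Convergence of Upstream Schemes
for Multiphase Flow with Arbitrary Corey Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for the one-dimensional flow of $N$ immiscible
phases in a porous medium with relative permeabilities $s_i^\beta$. The number of
phases, the exponent $\beta>1$, and the viscosities are arbitrary. For $N\ge3$ the
system has umbilic points and is not genuinely nonlinear, so the classical
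reductions of Young measures do not apply. We generate entropies from a conformal
map onto a slit strip. Their Hessians are holomorphic functions of the spectral
parameter with nonnegative imaginary part, which controls the entropy production
at all degenerate states. Analytic continuation in the same parameter replaces
genuine nonlinearity. As applications, for all measurable data, the viscosity
method for the Cauchy problem and the explicit and implicit upstream schemes for
the injection problem converge along subsequences to global entropy solutions.
Periodic entropy solutions decay to their mean.
\end{abstract}

\keywords{Three-phase flow, multiphase flow, Corey model, umbilic point,
compensated compactness, vanishing viscosity, upstream scheme}
\subjclass[2020]{35L65, 35L80, 76S05, 65M12, 35B40}
\maketitle

\section{Introduction}

The horizontal flow of $N\ge2$ incompressible, immiscible phases in a porous
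medium, without capillarity, is described by the Buckley-Leverett system
\begin{equation}\label{BL}
\partial_t s_i+\partial_x f_i(s)=0,\qquad i=1,\dots,N.
\end{equation}
The vector of saturations takes values in the simplex
$$
\Delta=\Big\{s\in\R^N:\ s_i\ge0,\ \sum_i s_i=1\Big\},
$$
whose relative interior is denoted by $\Delta^\circ$. In the Corey model with
exponent $\beta>1$ and viscosities $\mu_i>0$, the fractional flows are
\begin{equation}\label{corey}
f_i=\frac{k_i}{K},\qquad k_i=\frac{s_i^\beta}{\mu_i},\qquad K=\sum_j k_j.
\end{equation}
The porosity, total velocity, residual saturations, and end-point permeabilities
have been scaled out. The total mobility $K$ has a positive minimum on $\Delta$,
and $f$ is a Lipschitz homeomorphism of $\Delta$. The case $N=3$ is the flow of
water, oil, and gas.

An \emph{entropy pair} is a pair of functions
$\eta,q\in C(\Delta)\cap C^2(\Delta^\circ)$ with $Dq=D\eta\,Df$, where $D$ is
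the differential along $\Delta^\circ$. The pair is \emph{convex} if $\eta$ is
convex. Examples are $\pm(s_i,f_i)$ and
\begin{equation}\label{H}
H=\sum_i s_i\log s_i,\qquad q_H=\frac1\beta\sum_i f_i\log(\mu_if_i),
\end{equation}
for which $D^2H(\sigma,\sigma)=\sum_i\sigma_i^2/s_i\ge|\sigma|^2$. An
\emph{entropy solution} in an open set $\Omega\subset\R^2$ is a measurable map
$s:\Omega\to\Delta$ such that $\partial_t\eta(s)+\partial_xq(s)\le0$ in
$\mathcal D'(\Omega)$ for every convex pair. In particular, it is a weak solution
of \eqref{BL}.

\smallskip
Set $v_i=s_i^{\beta-1}/\mu_i$. The characteristic speeds of \eqref{BL} are
$\beta\xi/K$, where $\xi$ runs over the $N-1$ roots of
$$
\sum_i k_i\prod_{j\ne i}(\xi-v_j)=0.
$$
These roots interlace the $v_i$, so they are real and nonnegative, but they need
not be distinct. For $N=3$ the two speeds coincide at the interior umbilic point
$v_1=v_2=v_3$ and at the three vertices of $\Delta$. Genuine nonlinearity fails
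already for $N=2$, where the flux is $S$-shaped.

\smallskip
The two-phase problem goes back to Buckley-Leverett \cite{BL} and is covered by
the theory of scalar conservation laws. Three-phase flow motivated the
classification of umbilic points by Schaeffer-Shearer \cite{SS}. Since then most
of the work has concerned Riemann problems for $N=3$ and $\beta=2$; see
Isaacson-Marchesin-Plohr-Temple \cite{IMPT}, Marchesin-Plohr \cite{MP},
Azevedo-de Souza-Furtado-Marchesin-Plohr \cite{ASFMP}, and the recent papers
\cite{LFSM,LLPM}. Frid-Shelukhin \cite{FS} treated a class of three-phase models
with fixed capillarity. For \eqref{BL} itself, the general theorems of Glimm
\cite{Glimm} and Bianchini-Bressan \cite{BB} need data of small variation near a
strictly hyperbolic state. We know of no existence theorem in the literature for
general large data when $N\ge3$.

For large data, the main tool is the compensated compactness method of Murat
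\cite{Murat1,Murat2} and Tartar \cite{Tartar}. DiPerna \cite{DiPerna} and Serre
\cite{Serre1} developed it for strictly hyperbolic $2\times2$ systems. It extends
to larger systems with a full set of Riemann invariants, under nonlinearity
assumptions; see Serre \cite{Serre2} and, for Langmuir chromatography,
James-Peng-Perthame \cite{JPP}. The results closest to ours are those of Chen-Kan
\cite{CK1,CK2}, who proved compactness and convergence of approximations for
certain classes of $2\times2$ systems with quadratic flux and an isolated umbilic
point.

On the algebraic side, Ferapontov-Tsarev \cite{FT} found Riemann invariants for
chromatography systems with power-law isotherms, which are closely related to
\eqref{BL}--\eqref{corey}. Pavlov \cite{Pavlov} gave generating functions for
their conservation laws, and our formula \eqref{PQ} is of this kind. The
description of Riemann invariants as the tips of the slits of a conformal map is
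due to Gibbons-Tsarev \cite{GT}, for reductions of the Benney equations.

\smallskip
Two difficulties remain once such formulas are at hand. First, the entropies can
have very large Hessians where several phases vanish, and the dissipation of $H$
gives no bound on their production there. We observe that, after one integration
in the spectral parameter, the Hessian has nonnegative imaginary part. Harnack's
inequality then bounds all the Hessians we need by that of one Lipschitz convex
entropy. Second, without genuine nonlinearity, the commutation identity leads at
first only to the conclusion that the entropies attached to an oscillating Riemann
invariant have a common positive mean speed. We continue this relation analytically to
values of the parameter at which the speed tends to zero, and reach a
contradiction. Neither argument requires any analysis of the umbilic points or of
the inflection loci.

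\smallskip
Section 2 contains the compactness framework. In Section 3 we apply it to the
viscosity method, the Cauchy problem, and the decay of periodic solutions. In
Section 4 we apply it to the upstream schemes and the injection problem.

\section{Compactness Framework for Approximate Multiphase Flows}

Fix $N\ge2$, $\beta>1$, and $\mu_1,\dots,\mu_N>0$. Consider a sequence of
measurable functions $s^\e(t,x)$ on an open set $\Omega\subset\R^2$ with the
following properties:

\medskip
(A.1). $s^\e\in\Delta$ \emph{a.e.} in $\Omega$;

\smallskip
(A.2). For every convex entropy pair $(\eta,q)$ with $\eta$ Lipschitz on
$\Delta$, the sequence $\partial_t\eta(s^\e)+\partial_xq(s^\e)$ lies in a compact
subset of $H^{-1}_{loc}(\Omega)$.

\begin{theorem}[Compactness framework]\label{main}
If $s^\e$ satisfies {\rm (A.1)--(A.2)}, then a subsequence converges a.e. in
$\Omega$ to a function $s:\Omega\to\Delta$.
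\end{theorem}

\noindent\textbf{Proof}.
Steps 1--3 construct the entropies, and Steps 4--7 reduce the Young measure.
Constants denoted by $C$ never depend on the state $s\in\Delta$.

\medskip
\emph{Step 1. The conformal map}. Put
$$
\theta=\frac1{\beta-1},\qquad m_i=\mu_i^\theta,\qquad y_i=\frac{s_i}{m_i},
$$
so that $\sum_im_iy_i=1$ and $k_i=m_iy_i^\beta$. On the convex sector
$\Sigma=\{0<\arg r<\pi/\beta\}$ define, with principal powers,
$$
\phi(r)=\int_0^r\frac{\tau^{\beta-1}}{1-\tau^{\beta-1}}\,d\tau .
$$
This function has the following properties.

\smallskip
(a) $\im\phi'>0$ in $\Sigma$, since $\phi'=-1+(1-r^{\beta-1})^{-1}$ and
$\im r^{\beta-1}>0$. Also $\phi(r)=O(|r|^\beta)$ as $r\to0$, and $\phi'(r)\to-1$
as $r\to\infty$.

\smallskip
(b) $\phi$ is continuous on $\overline\Sigma\setminus\{1\}$, and
$\phi(r)+\theta\log(1-r)$ is holomorphic near $r=1$. Hence $\re\phi\to+\infty$ as
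$r\to1$, and $\re\phi\ge-C|r|$ everywhere. Moreover, $\im\phi=0$ on $(0,1)$ and
$\im\phi=\pi\theta$ on $(1,\infty)$. The function $\phi$ continues analytically
across both intervals, and $\phi''>0$ on them.

\smallskip
(c) $\im\phi\le0$ on the ray $\arg r=\pi/\beta$, because there
$d\phi/d|r|=-|r|^{\beta-1}/(1-r^{\beta-1})$ has negative imaginary part. Also
$\im\phi\le\pi\theta$ in $\Sigma$. Indeed, by (a) and (b), $\im\phi(r+\tau)$
increases to $\pi\theta-\im r$ as the real number $\tau$ increases to $+\infty$.

\smallskip
For $s\in\Delta$ and $z\in\Sigma$ let
\begin{equation}\label{Phi}
\Phi(z)=\Phi(z;s)=\sum_i m_i\,\phi(y_iz).
\end{equation}
Since $\im\Phi'>0$ on the convex set $\Sigma$, integration along segments shows
that $\Phi$ is injective.

To describe its image, set $h(S)=\pi\theta\sum_{i\in S}m_i$ for
$S\subset\{1,\dots,N\}$. Let $0=h_0<h_1<\dots<h_L$ be the distinct values of
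$h(S)$, and let
$$
\Pi_\ell=\{\lambda\in\mathbb C:\ h_{\ell-1}<\im\lambda<h_\ell\},\qquad
1\le\ell\le L .
$$
Given $s$, let $\hat y_1>\dots>\hat y_n$ be the distinct positive values among the
$y_i$, and put
$$
S_j=\{i:\ y_i\ge\hat y_j\},\qquad \bar h(s)=h(S_n),\qquad
J_j=(1/\hat y_j,\,1/\hat y_{j+1}),
$$
where $1/\hat y_{n+1}=\infty$. By (a) and (b), $\Phi$ is real and increasing on
$[0,1/\hat y_1)$. On $J_j$ we have $\im\Phi=h(S_j)$ and $\Phi''>0$. If $j<n$, then
$\re\Phi\to+\infty$ at both ends of $J_j$. On $J_n$ we have $\Phi'<0$, and
$\re\Phi$ decreases from $+\infty$ to $-\infty$. For $1\le\ell\le L$ define
$$
R_\ell(s)=
\begin{cases}
\min_{J_j}\re\Phi &\text{if $h_\ell=h(S_j)$ for some $j<n$},\\
-\infty &\text{if $h_\ell\ge\bar h(s)$},\\
+\infty &\text{otherwise},
\end{cases}
$$
and consider the slit strip
$$
U(s)=\{0<\im\lambda<\bar h(s)\}\setminus
\bigcup_\ell\{c+\ii h_\ell:\ c\ge R_\ell(s)\}.
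$$

The set $U(s)$ is connected and, by the above and (c), contains no boundary value
of $\Phi$. Furthermore, $|\Phi|\to\infty$ at the points $1/\hat y_j$ and at
infinity. Thus $\Phi(\Sigma)\cap U(s)$ is open and closed in $U(s)$. It contains
the images of points just above $(0,1/\hat y_1)$, so $U(s)\subset\Phi(\Sigma)$.
Let $z(\lambda,s)\in\Sigma$ be the inverse of $\Phi$ on $U(s)$, and set
\begin{equation}\label{PQ}
P(\lambda,s)=\frac1{z(\lambda,s)},\qquad
Q(\lambda,s)=\frac{P(\lambda,s)^\beta}{K(s)} .
\end{equation}
We put $P=Q=0$ when $\im\lambda>\bar h(s)$. Then $P$ and $Q$ are holomorphic in
each $\Pi_\ell$, for every $s\in\Delta$. Since $|\Phi(z)|\le C|z|^\beta$ for small
$z$, and $\re\Phi(z)\ge-C|z|$, we have
\begin{equation}\label{bounds}
|P|\le C\big(1+|\lambda|^{-1/\beta}\big),\qquad\text{and}\qquad
|P|\le\frac{C}{|\re\lambda|}\quad\text{if }\re\lambda<0 .
\end{equation}

For fixed $\lambda\in\Pi_\ell$, the functions $P$ and $Q$ are continuous on the
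closed simplex. If $\im\lambda<\bar h(s)$, continuity at $s$ follows from
Hurwitz's theorem and injectivity. Suppose that $\im\lambda>\bar h(s)$, and let
$s^k\to s$ with $\bar h(s^k)>\im\lambda$. If a subsequence of $z(\lambda,s^k)$
were bounded, the terms of \eqref{Phi} with $s_i=0$ would tend to zero, and (c)
would give $\im\lambda\le\bar h(s)$. Hence $P(\lambda,s^k)\to0$.

\medskip
\emph{Step 2. The entropies and their Hessians}. On $\Pi_\ell\times\Delta^\circ$
the function $z$ is smooth, and holomorphic in $\lambda$. Put
$$
r_i=y_iz,\qquad w_i=-\theta\log(1-r_i^{\beta-1}),
$$
so that $0<\im w_i<\pi\theta$, and define
$$
E=\sum_is_iw_i,\qquad F=\sum_if_iw_i+\log z+\frac1\beta\log K .
$$
Let $d$ be the differential in $(\lambda,s)$. We have
$dw_i=\phi'(r_i)\,d\log r_i$. Differentiating $\lambda=\sum_im_i\phi(r_i)$
therefore gives
\begin{equation}\label{id1}
\sum_is_i\,dw_i=P\,d\lambda .
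\end{equation}
From $r_i^{\beta-1}(1+\phi'(r_i))=\phi'(r_i)$ and
$f_i=s_ir_i^{\beta-1}z^{1-\beta}/K$ we obtain
$$
\sum_if_i\,(dw_i+d\log r_i)=\frac{z^{1-\beta}}K\sum_is_i\,dw_i=Q\,d\lambda .
$$
Since $\sum_if_i\,d\log r_i=d\log z+\frac1\beta\,d\log K$, it follows that
\begin{equation}\label{id2}
dE=\sum_iw_i\,ds_i+P\,d\lambda,\qquad dF=\sum_iw_i\,df_i+Q\,d\lambda .
\end{equation}
Thus $DF=DE\,Df$ for fixed $\lambda$, and $(P,Q)=\partial_\lambda(E,F)$ is a
complex-valued entropy pair.

Now fix $\lambda$, and let a dot denote the derivative in a real direction
$\sigma$ tangent to $\Delta$. Write $X_i=\sigma_i/s_i\in\R$ and
$\alpha=-\dot z/z\in\mathbb C$. Then $\dot w_i=\phi'(r_i)(X_i-\alpha)$, and
$\sum_is_i\dot w_i=0$ by \eqref{id1}. Hence
\begin{equation}\label{herglotz}
D^2E(\sigma,\sigma)=\sum_is_iX_i\dot w_i
=\sum_is_i(X_i-\bar\alpha)\dot w_i
=\sum_is_i\,\phi'(r_i)\,|X_i-\alpha|^2 .
\end{equation}
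By (a), the imaginary part of \eqref{herglotz} is nonnegative. By \eqref{id2},
$\im E$ and $\im F$ have bounded gradients in $s$, so they extend to a Lipschitz
convex entropy pair on $\Delta$. Let
$$
\eta_*=\sum_{\ell=1}^L\im E(\lambda_\ell,\cdot),\qquad
\lambda_\ell=\frac{\ii}2(h_{\ell-1}+h_\ell).
$$

Let $\delta(\lambda)$ be the distance from $\lambda\in\Pi_\ell$ to
$\partial\Pi_\ell$. If $W$ is holomorphic in $\Pi_\ell$ and $\im W\ge0$, then the
Schwarz lemma and Harnack's inequality give
$$
|W'(\lambda)|\le\frac{2\im W(\lambda)}{\delta(\lambda)},\qquad
\im W(\lambda)\le\frac{C_A}{\delta(\lambda)}\im W(\lambda_\ell)
\quad\text{for }|\re\lambda|\le A .
$$
We apply this to $W=w_i$ and to $W=D^2E(\sigma,\sigma)$. For $s\in\Delta^\circ$
and $|\re\lambda|\le A$ we find
\begin{equation}\label{dom}
|DP|+|DQ|\le\frac C{\delta(\lambda)},\qquad
|D^2P(\sigma,\sigma)|\le\frac{C_A}{\delta(\lambda)^2}\,D^2\eta_*(\sigma,\sigma).
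\end{equation}

Let $\mathcal A$ be the complex linear span of the pairs in (A.2). A real entropy
pair with bounded $D\eta$ and $|D^2\eta(\sigma,\sigma)|\le
CD^2\eta_*(\sigma,\sigma)$ belongs to $\mathcal A$, because
$\eta=(\eta+C\eta_*)-C\eta_*$. Taking real and imaginary parts in \eqref{dom}, we
conclude that $(P,Q)(\lambda,\cdot)\in\mathcal A$ for every
$\lambda\in\bigcup_\ell\Pi_\ell$.

\medskip
\emph{Step 3. Boundary values on the slits}. Fix $1\le\ell<L$. For $c\in\R$ let
$$
P_c^\pm(s)=\lim_{\tau\downarrow0}P(c+\ii h_\ell\pm\ii\tau,s),\qquad
Q_c^\pm=(P_c^\pm)^\beta/K .
$$
These limits exist for all $c$ and $s$. They vanish if $\bar h(s)<h_\ell$. If
$\bar h(s)\ge h_\ell$, there are three cases.

If $c<R_\ell(s)$, then $c+\ii h_\ell\in U(s)$. Thus $P_c^+=P_c^-$, with argument
in $(-\pi/\beta,0)$.

If $c>R_\ell(s)$, then $h_\ell=h(S_j)$ for some $j$. For $j<n$, the equation
$\re\Phi=c$ has two roots $z_1<z_2$ in $J_j$, and $\Phi'(z_1)<0<\Phi'(z_2)$. Local
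inversion and injectivity give $P_c^-=1/z_1$ and $P_c^+=1/z_2$. For $j=n$ there is
only the root $z_1$, and $P_c^+=0$. In both situations $P_c^->P_c^+\ge0$.

If $c=R_\ell(s)$, let $z_0$ be the minimum point of $\re\Phi$ in $J_j$. Since
$\Phi$ is open and injective in $\Sigma$, it does not take the boundary value
$\Phi(z_0)$ in $\Sigma$. So $z_0$ is the only possible limit point of
$z(\lambda,s)$, and $P_c^\pm=1/z_0$.

We can therefore define the real functions
$$
(\chi_c,\psi_c)=(P_c^--P_c^+,\ Q_c^--Q_c^+),\qquad
(\tilde\chi_c,\tilde\psi_c)=-(\im P_c^\pm,\ \im Q_c^\pm).
$$
They are nonnegative. On the set $\{\bar h\ge h_\ell\}$,
\begin{equation}\label{supp}
\chi_c>0\iff\psi_c>0\iff R_\ell<c,\qquad
\tilde\chi_c>0\iff\tilde\psi_c>0\iff R_\ell>c .
\end{equation}
The mean value theorem, the inequality $\sin\beta\omega\le\beta\sin\omega$ for
$0<\omega<\pi/\beta$, and \eqref{bounds} yield
\begin{equation}\label{slow}
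\psi_c+\tilde\psi_c\le C|c|^{1-\beta}(\chi_c+\tilde\chi_c)\qquad\text{for }c<0 .
\end{equation}

Different sets $S$ may have the same height $h(S)$, for instance when two
viscosities are equal. To distinguish them we need localized entropies. For
$g\in C_c^\infty(\R)$ let
$$
(\chi[g],\psi[g])=\int_\R g(c)\,(\chi_c,\psi_c)\,dc,
\qquad
O_S=\Big\{s\in\Delta:\ \min_{i\in S}y_i>\max_{i\notin S}y_i\Big\}.
$$
We claim that
\begin{equation}\label{local}
\mathbf 1_{O_S}\,(\chi[g],\psi[g])\in\mathcal A\qquad\text{whenever }h(S)=h_\ell .
\end{equation}
Extend $g$ to the complex plane by
$$
\tilde g(c+\ii h_\ell+\ii\tau)
=\rho(\tau)\big(g(c)+\ii\tau g'(c)-\tfrac12\tau^2g''(c)\big),
$$
where $\rho$ is a smooth cutoff with small support that equals $1$ near $0$. Then
$|\bar\partial\tilde g|\le C\tau^2$. Green's formula in $\Pi_\ell$ and
$\Pi_{\ell+1}$ gives
$$
(\chi[g],\psi[g])=-2\ii\iint\bar\partial\tilde g\;(P,Q)\,dc\,d\tau .
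$$
By Step 1 this pair is continuous on $\Delta$. By \eqref{dom} we may differentiate
under the integral. So it is an entropy pair, $D\chi[g]$ is bounded, and
$|D^2\chi[g](\sigma,\sigma)|\le CD^2\eta_*(\sigma,\sigma)$.

The sets $O_S$ with $h(S)=h_\ell$ are disjoint and relatively open, and the pair
vanishes outside their union. Hence its product with $\mathbf 1_{O_S}$ is
continuous on $\Delta$. When $s\in O_S$ approaches a point of
$\partial O_S\cap\Delta^\circ$, the corresponding interval $J_j$ shrinks to a
point, and $R_\ell(s)\to+\infty$ by (b). The product therefore vanishes near
$\partial O_S\cap\Delta^\circ$. It is thus an entropy pair with the same bounds,
and \eqref{local} follows.

\medskip
\emph{Step 4. The commutation identity}. By (A.1), a subsequence of $s^\e$
generates a Young measure $\nu_{t,x}$ on $\Delta$. By (A.2) and the div-curl lemma
\cite{Murat1,Tartar}, for almost every $(t,x)$,
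\begin{equation}\label{tartar}
\av{\eta_1q_2-\eta_2q_1}=\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1}
\qquad\text{for all }(\eta_1,q_1),(\eta_2,q_2)\in\mathcal A,
\end{equation}
where $\av{\cdot}$ is the integral against $\nu=\nu_{t,x}$. The exceptional set is
independent of the pairs because $C(\Delta)$ is separable. By \eqref{bounds} and
dominated convergence, \eqref{tartar} also holds for the pairs $(\chi_c,\psi_c)$
and $(\tilde\chi_c,\tilde\psi_c)$. It remains to prove that a probability measure
$\nu$ satisfying \eqref{tartar} is a Dirac mass.

\medskip
\emph{Step 5. The entropies of one slit have no common mean speed}. Let
$1\le\ell<L$, and suppose that $\bar h\ge h_\ell$ holds $\nu$-a.e. Let
$r_-\ge-\infty$ be the $\nu$-essential infimum of $R_\ell$, and let
$r_-<r_+\le+\infty$. We claim that there is no $a\in\R$ such that
\begin{equation}\label{speed}
\av{\psi_c}=a\av{\chi_c}\quad\text{and}\quad
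\av{\tilde\psi_c}=a\av{\tilde\chi_c}\qquad\text{for all }c\in(r_-,r_+).
\end{equation}

Suppose that there is. Then $a>0$ by \eqref{supp}. The function
$$
G(\lambda)=\av{Q(\lambda,\cdot)-aP(\lambda,\cdot)}
$$
is holomorphic in $\Pi_\ell\cup\Pi_{\ell+1}$ and bounded near the line
$\im\lambda=h_\ell$. Its vertical limits $G^\pm(c)$ on this line satisfy
$$
G^-(c)-G^+(c)=\av{\psi_c-a\chi_c},\qquad
\im G^\pm(c)=-\av{\tilde\psi_c-a\tilde\chi_c}.
$$
The jump vanishes for $c\in(r_-,r_+)$ by \eqref{speed}, and for $c\le r_-$ by
\eqref{supp}. By Green's formula, $\bar\partial G=0$ in the sense of distributions
across $\{c+\ii h_\ell:\ c<r_+\}$, so $G$ extends holomorphically across this set.
Thus $\im G^\pm$ is real analytic on $(-\infty,r_+)$. It vanishes on $(r_-,r_+)$,
hence identically.

Consequently both identities in \eqref{speed} hold for \emph{all} $c<r_+$. By
\eqref{supp}, $\av{\chi_c+\tilde\chi_c}>0$ for all $c$ with at most one exception.
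Adding the two identities and using \eqref{slow}, we obtain
$a\le C|c|^{1-\beta}$ for all sufficiently negative $c$. This contradicts $a>0$.

\medskip
\emph{Step 6. The slit strip is the same for $\nu$-almost all states}. Let
$h_{\ell_*}$ be the smallest value that $\bar h$ takes with positive probability.
Let $1\le\ell\le\ell_*$ with $\ell<L$, and let $r_-$ and $r_+$ be the essential
infimum and supremum of $R_\ell$. Suppose that $r_-<r_+$.

We use entropies with disjoint supports, as in Serre \cite{Serre1}. For
$r_-<c'\le c<r_+$, \eqref{supp} shows that $(\chi_{c'},\psi_{c'})$ and
$(\tilde\chi_c,\tilde\psi_c)$ have positive averages and are never both nonzero.
Thus \eqref{tartar} gives
$$
\frac{\av{\psi_{c'}}}{\av{\chi_{c'}}}=\frac{\av{\tilde\psi_c}}{\av{\tilde\chi_c}} .
$$
Both quotients are therefore equal to one constant on $(r_-,r_+)$, which Step 5
excludes. Hence $R_\ell$ is constant $\nu$-a.e.

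If $\ell_*<L$, then $R_{\ell_*}=-\infty$ with positive probability, hence
$\nu$-a.e., and so $\bar h=h_{\ell_*}$ $\nu$-a.e. If $\ell_*=L$, the last equality
is obvious. In either case $U(s)$ is independent of $s$ outside a $\nu$-null set.

\medskip
\emph{Step 7. The measure $\nu$ is a Dirac mass}. The set $U(s)$ determines $n$
and the heights $h(S_1),\dots,h(S_n)$. It thus determines the weights
$\hat m_j=\sum_{i\in S_j\setminus S_{j-1}}m_i$, where $S_0=\emptyset$. We show
that it also determines $\hat y$. This is clear if $n=1$. For $n\ge2$, write
$\Phi=\sum_j\hat m_j\phi(\hat y_jz)$, and consider the map
$$
T:Y\to\R^{n-1},\qquad T_k(\hat y)=\min_{J_k}\re\Phi,
$$
on the convex set
$Y=\{\hat y_1>\dots>\hat y_n>0,\ \sum_j\hat m_j\hat y_j=1\}$.

Let $z_k\in J_k$ be the minimum point, which is nondegenerate. For a vector
$\sigma$ tangent to $Y$ we have $\sum_j\hat m_j\sigma_j=0$, and so
$$
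DT_k\,\sigma=z_k\sum_j\hat m_j\sigma_j\,\phi'(\hat y_jz_k)=z_k\,V(z_k^{\beta-1}),
\qquad
V(\zeta)=\sum_j\frac{\hat m_j\sigma_j}{1-\hat y_j^{\beta-1}\zeta}.
$$
The numerator of $V$ has degree at most $n-1$, and $V(0)=0$. If $DT\,\sigma=0$,
then $V$ has $n$ zeros. Hence $V\equiv0$ and $\sigma=0$. So $T$ is a local
diffeomorphism.

The map $T$ is also proper. Let $\hat y\to y^*\in\partial Y$. If $y_n^*>0$, then
some $J_k$ shrinks to a point, and $T_k\to+\infty$. If $y_n^*=0$, let $k$ be the
last index with $y_k^*>0$. Every fixed $z>1/y_k^*$ eventually lies in $J_k$, so
$\limsup T_k\le\sum_j\hat m_j\re\phi(y_j^*z)$. Letting $z\to\infty$ shows that
$T_k\to-\infty$. A proper local diffeomorphism is a covering map, and $\R^{n-1}$
is simply connected. Hence $T$ is injective.

It follows that $\hat y$, and with it $\Phi$, $K$, $P$, and $Q$, are independent
of $s$ outside a $\nu$-null set. The state is determined by $\hat y$ and the sets
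$S_1,\dots,S_n$. Suppose that some $S_j$ is not $\nu$-a.e. constant. Then its
height $h_\ell$ satisfies $\ell<L$, and there is a set $S$ of that height for
which $\gamma=\nu(O_S)$ lies in $(0,1)$. Applying \eqref{tartar} to two pairs of
the form \eqref{local}, we get
$$
\gamma(1-\gamma)\big(\chi[g_1]\psi[g_2]-\chi[g_2]\psi[g_1]\big)=0
\qquad\text{for all }g_1,g_2\in C_c^\infty(\R),
$$
where each function stands for its $\nu$-a.e. constant value. On
$(R_\ell,\infty)$ the functions $\chi_c$ and $\psi_c$ are positive and continuous
in $c$. So $\psi_c=a\chi_c$ there for some constant $a$, while
$\tilde\chi_c=\tilde\psi_c=0$. This is \eqref{speed} with $r_+=\infty$, contrary
to Step 5.

Thus $\nu_{t,x}$ is a Dirac mass for almost every $(t,x)$. The subsequence
converges in $L^1_{loc}(\Omega)$, and a further subsequence converges \emph{a.e.}
\qed

\begin{remark}\rm
If the $v_i$ are positive and distinct, the critical points $z_k$ of $\Phi$ give
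the characteristic speeds $\beta z_k^{1-\beta}/K$, and the finite $R_\ell$ are
Riemann invariants. As a state approaches an interior umbilic point, the
corresponding slits recede to $+\infty$, while $P(\lambda,\cdot)$ stays analytic.
This is why the umbilic points need no separate treatment.
\end{remark}

To verify (A.2) we use Murat's lemma \cite{Murat2,Tartar}: a sequence that is
bounded in $W^{-1,\infty}_{loc}$, and is the sum of a sequence compact in
$H^{-1}_{loc}$ and a sequence of locally uniformly bounded measures, is compact in
$H^{-1}_{loc}$. Nonpositive distributions that are bounded in
$W^{-1,\infty}_{loc}$ are locally uniformly bounded measures. Theorem \ref{main}
therefore has the following consequence.

\begin{theorem}[Compactness of entropy solutions]\label{exact}
Every sequence of entropy solutions of \eqref{BL} in $\Omega$ has a subsequence
that converges a.e. to an entropy solution in $\Omega$.
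\end{theorem}

\section{Vanishing Viscosity Limit for the Cauchy Problem}

Our first application concerns flow on the whole line.

\medskip
$\mathbf{Problem~1}$: Given a measurable function $s^{in}:\R\to\Delta$, find a
measurable function $s:(0,\infty)\times\R\to\Delta$ such that
\begin{equation}\label{P1}
\int_0^\infty\!\!\int_\R\big(\eta(s)\varphi_t+q(s)\varphi_x\big)\,dx\,dt
+\int_\R\eta(s^{in})\varphi(0,x)\,dx\ge0
\end{equation}
for every convex entropy pair and every nonnegative $\varphi\in C_c^\infty(\R^2)$.

\medskip
Let $j_\e$ be a standard mollifier. For $0<\e<1$ consider
\begin{equation}\label{visc}
\partial_ts^\e+\partial_xf(s^\e)=\e\,\partial_x^2s^\e,\qquad
s_i^\e(0,\cdot)=(1-\e)\,j_\e*s_i^{in}+\frac\e N .
\end{equation}

\begin{theorem}[Vanishing viscosity limit]\label{thmvisc}
For every measurable $s^{in}:\R\to\Delta$, problem \eqref{visc} has a global
smooth solution with values in $\Delta^\circ$. Every sequence $\e\to0$ has a
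subsequence along which $s^\e$ converges a.e. to a solution of
$\mathbf{Problem~1}$.
\end{theorem}

\noindent\textbf{Proof}. There are three steps.

\smallskip
1. Extend $k_i$, $v_i$, and $f$ to the hyperplane $\sum_is_i=1$ by replacing $s_i$
with $\max\{s_i,0\}$. The extended flux is bounded, with a bounded and H\"older
continuous derivative. Duhamel's formula gives a unique global classical solution
in this hyperplane, with $s^\e$ and $\partial_xs^\e$ bounded on each strip
$[0,T]\times\R$. Each component solves
$$
\partial_ts_i^\e+\frac{\beta v_i}K\,\partial_xs_i^\e
-\frac{v_i\,\partial_xK}{K^2}\,s_i^\e=\e\,\partial_x^2s_i^\e,
$$
which we regard as a linear equation with bounded coefficients. By the maximum
principle, $s_i^\e\ge(\e/N)e^{-C(\e,T)t}$ on $[0,T]\times\R$. Hence $s^\e$ takes
values in $\Delta^\circ$ and is smooth. In particular, (A.1) holds.

\smallskip
2. For every convex pair,
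\begin{equation}\label{balance}
\partial_t\eta(s^\e)+\partial_xq(s^\e)
=\e\,\partial_x^2\eta(s^\e)-\e\,D^2\eta(\partial_xs^\e,\partial_xs^\e).
\end{equation}
Since $\eta$ and $q$ are bounded, testing with a cutoff shows that the last term
is bounded in $L^1_{loc}$, uniformly in $\e$. Taking $\eta=H$, we see that
$\sqrt\e\,\partial_xs^\e$ is bounded in $L^2_{loc}$. If $\eta$ is Lipschitz, it
follows that $\e\,\partial_x^2\eta(s^\e)\to0$ in $H^{-1}_{loc}$. Murat's lemma
gives (A.2).

\smallskip
3. By Theorem \ref{main}, a subsequence converges \emph{a.e.} We multiply
\eqref{balance} by $\varphi\ge0$, integrate by parts, drop the last term, and pass
to the limit. Since $s^\e(0,\cdot)\to s^{in}$ in $L^1_{loc}$, this yields
\eqref{P1}. \qed

\medskip
Periodic data give periodic solutions in Theorem \ref{thmvisc}. Their behavior for
large time follows from Theorem \ref{exact} by the scaling argument of Chen-Frid
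\cite{CF}.

\begin{theorem}[Decay of periodic solutions]
Let $s$ be an entropy solution in $\{t>0\}$ with period $1$ in $x$, and let
$\bar s$ be its spatial mean, which is constant in time. Then
$$
\operatorname*{ess\,lim}_{t\to\infty}\int_0^1|s(t,x)-\bar s|^2\,dx=0 .
$$
\end{theorem}

\noindent\textbf{Proof}.
The functions $s(Tt,Tx)$ are entropy solutions with period $1/T$ and mean
$\bar s$. They converge weakly to $\bar s$ as $T\to\infty$, and hence in
$L^1_{loc}$ by Theorem \ref{exact}. Thus
$$
I(t)=\int_0^1H(s(t,x))\,dx-H(\bar s)
$$
satisfies $T^{-1}\int_0^TI\,dt\to0$. By the entropy inequality, $I$ is
nonincreasing outside a null set, so its essential limit is zero. Since
$H-\frac12|s|^2$ is convex, Jensen's inequality gives
$I(t)\ge\frac12\int_0^1|s-\bar s|^2dx$. \qed

\section{Convergence of the Upstream Schemes for the Injection Problem}

We now let the medium occupy the half-line $x>0$. At $x=0$ a mixture is injected
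with prescribed fractional flows $f^b(t)\in\Delta$. We write $s^b=f^{-1}(f^b)$.

\medskip
$\mathbf{Problem~2}$: Given measurable functions
$s^{in},f^b:(0,\infty)\to\Delta$, find a measurable function
$s:(0,\infty)^2\to\Delta$ such that
\begin{equation}\label{P2}
\int_0^\infty\!\!\int_0^\infty\!\big(\eta(s)\varphi_t+q(s)\varphi_x\big)dx\,dt
+\int_0^\infty\!\eta(s^{in})\varphi(0,x)\,dx
+\int_0^\infty\! q(s^b)\varphi(t,0)\,dt\ge0
\end{equation}
for every convex entropy pair and every nonnegative $\varphi\in C_c^\infty(\R^2)$.

\medskip
Fix a mesh ratio $\kappa>0$, and consider the cells
$$
C_j^n=[n\kappa\e,(n+1)\kappa\e)\times[(j-1)\e,j\e),\qquad j\ge1,\quad n\ge0 .
$$
The upstream scheme is
\begin{equation}\label{scheme}
s_j^{n+1}=s_j^n-\kappa\big(f(s_j^{n+\vartheta})-f(s_{j-1}^{n+\vartheta})\big).
\end{equation}
It is explicit for $\vartheta=0$ and implicit for $\vartheta=1$. Here $s_j^0$ is
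the average of $s^{in}$ over $((j-1)\e,j\e)$, and $s_0^{n+\vartheta}$ is the
average of $s^b$ over $(n\kappa\e,(n+1)\kappa\e)$. Put $s^\e=s_j^n$ on $C_j^n$.
Let $\Lambda$ be the Lipschitz constant of $f$ on $\Delta$ in the $\ell^1$ norm.

\begin{theorem}[Convergence of the upstream schemes]\label{thmscheme}
Suppose that $\vartheta=1$, or that $\vartheta=0$ and $\kappa\Lambda<1$. Then, for
all measurable data, \eqref{scheme} has a unique solution with values in $\Delta$.
Every sequence $\e\to0$ has a subsequence along which $s^\e$ converges a.e. to a
solution of $\mathbf{Problem~2}$.
\end{theorem}

\noindent\textbf{Proof}.
The first two steps give cell entropy inequalities by a convexity argument of the
type used by Bouchut \cite{Bouchut} for flux splittings.

\smallskip
1. Let $M=\alpha\,\mathrm{id}+\gamma f$ be one of the maps $\mathrm{id}$,
$\kappa f$, $\mathrm{id}+\kappa f$, or, if $\kappa\Lambda<1$,
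$\mathrm{id}-\kappa f$. For tangent vectors $\sigma,\sigma'$ at
$s\in\Delta^\circ$, put $X_i=\sigma_i/s_i$ and $X_i'=\sigma_i'/s_i$. Then
$$
D^2H(\sigma,Df\,\sigma')
=\beta\Big(\sum_if_iX_iX_i'-\sum_if_iX_i\sum_jf_jX_j'\Big).
$$
This form is symmetric and positive definite. So $Df$ is diagonalizable with
eigenvalues in $(0,\Lambda]$, and $DM$ has positive eigenvalues.

Comparing $s$ with a point of the face $\{s_i=0\}$ at $\ell^1$ distance $2s_i$
gives $f_i\le\Lambda s_i$. Hence the $i$-th component of $M(s)$ is nonnegative and
vanishes exactly when $s_i=0$. Thus
$M:\Delta^\circ\to(\alpha+\gamma)\Delta^\circ$ is a proper local diffeomorphism,
and so a diffeomorphism. The same holds on each face, where we have the same model
with fewer phases. Therefore $M$ is a homeomorphism of $\Delta$ onto
$(\alpha+\gamma)\Delta$.

Let $(\eta,q)$ be a convex pair and let $\Gamma=\alpha\eta+\gamma q$. Then
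$D\Gamma=D\eta\,DM$. So $\Gamma\circ M^{-1}$ has gradient $D\eta$, and its second
derivative in the direction $DM\,\sigma$ is $D^2\eta(\sigma,DM\,\sigma)$.
Differentiating $Dq=D\eta\,Df$ shows that $D^2\eta(\cdot,Df\,\cdot)$ is symmetric.
Distinct eigenspaces of $Df$ are thus orthogonal for $D^2\eta$, and
$D^2\eta(\sigma,DM\,\sigma)\ge0$. Hence $\Gamma\circ M^{-1}$ is convex, that is,
\begin{equation}\label{convex}
\Gamma(u')-\Gamma(u)\ge D\eta(u)\big(M(u')-M(u)\big)
\qquad\text{for }u,u'\in\Delta^\circ .
\end{equation}
If $\eta=H$ and $M=\kappa f$, formula \eqref{H} allows us to add
$\frac\kappa{2\beta}|f(u')-f(u)|^2$ to the right side.

\smallskip
2. Let $M_0=\mathrm{id}-(1-\vartheta)\kappa f$ and $M_1=\kappa f$. With $a=s_j^n$,
$b=s_{j-1}^{n+\vartheta}$, and $u=s_j^{n+1}$, the scheme reads
\begin{equation}\label{split}
M_0(u)+M_1(u)=M_0(a)+M_1(b).
\end{equation}
By Step 1, applied to $M_0+M_1$, this determines $u\in\Delta$ as a continuous
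function of $(a,b)\in\Delta^2$, and $u\in\Delta^\circ$ if $a,b\in\Delta^\circ$. In
particular, (A.1) holds. Add \eqref{convex} for $(M,u')=(M_0,a)$ and for
$(M,u')=(M_1,b)$. By \eqref{split} we obtain
\begin{equation}\label{cell}
e_j^n(\eta):=\eta(s_j^{n+1})-\eta(s_j^n)
+\kappa\big(q(s_j^{n+\vartheta})-q(s_{j-1}^{n+\vartheta})\big)\le0,
\end{equation}
and moreover $e_j^n(H)\le-\frac\kappa{2\beta}|f(u)-f(b)|^2$. By continuity both
inequalities hold for all $a,b\in\Delta$.

Regard $a$, $b$, and $u$ as functions that are constant on each cell. The sum of
$e_j^n(H)$ over the cells meeting a bounded rectangle telescopes and is $O(1/\e)$,
while each cell has area $\kappa\e^2$. Hence $f(u)-f(b)\to0$ in $L^2_{loc}$, and
so does $M_0(a)-M_0(u)$ by \eqref{split}. Since $f$ and $M_0$ have uniformly
continuous inverses,
\begin{equation}\label{close}
|u-a|+|u-b|\to0\qquad\text{locally in measure as }\e\to0 .
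\end{equation}

\smallskip
3. On $C_j^n$, let $\hat\eta^\e$ interpolate linearly in $t$ between $\eta(s_j^n)$
and $\eta(s_j^{n+1})$. Let $\hat q^\e$ interpolate linearly in $x$ between
$q(s_{j-1}^{n+\vartheta})$ and $q(s_j^{n+\vartheta})$. Then $\hat\eta^\e$ is
continuous in $t$, $\hat q^\e$ is continuous in $x$, and \eqref{cell} gives
\begin{equation}\label{interp}
\partial_t\hat\eta^\e+\partial_x\hat q^\e
=\sum_{j,n}\frac{e_j^n(\eta)}{\kappa\e}\,\mathbf 1_{C_j^n}\le0 .
\end{equation}
By Murat's lemma the left side is compact in $H^{-1}_{loc}$. By \eqref{close},
$\hat\eta^\e-\eta(s^\e)$ and $\hat q^\e-q(s^\e)$ tend to zero in $L^2_{loc}$. This
proves (A.2), and Theorem \ref{main} gives a subsequence that converges
\emph{a.e.}

The traces $\hat\eta^\e(0,\cdot)$ and $\hat q^\e(\cdot,0)$ converge in $L^1_{loc}$
to $\eta(s^{in})$ and $q(s^b)$. Testing \eqref{interp} with $\varphi\ge0$ and
passing to the limit yields \eqref{P2}. \qed

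\begin{remark}\rm
Theorem \ref{exact} needs no compactness of the data. It therefore applies to
alternating injection of water and gas, whose wave structure was studied in
\cite{MP}. Let $f^b$ be periodic with mean $\bar f$, and let $s^\delta$ solve
$\mathbf{Problem~2}$ with data $s^{in}$ and $f^b(t/\delta)$. As $\delta\to0$, a
subsequence converges \emph{a.e.} to an entropy solution in the open quadrant.
Taking $\eta=\pm s_i$ in \eqref{P2} shows that the limit is a weak solution with
initial data $s^{in}$ and constant injected flux $\bar f$. Thus the oscillations
imposed at the well do not persist in the reservoir.
\end{remark}

\begin{remark}\rm
The identities \eqref{id2} use that all phases have the same exponent. Unequal
exponents and gravity are not covered here. We also do not prove uniqueness, and
diffusion matrices other than that in \eqref{visc} may select different
undercompressive shocks; \emph{cf.} \cite{LLPM}.
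\end{remark}

\end{document}
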